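\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Sl{\mathcal S}
\newcommand\ov{\overline}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\FR}{FillRad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\title[The round sphere and the filling radius]
{The round sphere locally maximizes the filling radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp inequality between the filling radius and the volume
for Riemannian metrics near the round one on the $n$-sphere, $n\ge3$.
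The proof locates a small equilateral simplex, by means of an integral
transform over the edges of regular simplices and a second variation
along its kernel. Thus the round metric is a strict local maximum, up
to isometry and scaling, of the ratio $\FR/\vol^{1/n}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Filling radius and regular simplices}

A closed Riemannian $n$-manifold $M$ embeds in $L^\infty(M)$ by its
distance functions. Its filling radius is the infimum of all $r$ such
that $M$ bounds in its $r$-neighborhood. M.~Gromov \cite{Gr} introduced
this invariant and proved the inequality
\[
\FR(M)\le c_n\vol(M)^{1/n},
\]
from which he deduced his systolic inequality. New proofs and extensions
were found by S.~Wenger \cite{We}, by Y.~Liokumovich, B.~Lishak,
A.~Nabutovsky and R.~Rotman \cite{LLNR}, and by P.~Papasoglu \cite{Pa}.
Nabutovsky \cite{Na} obtained a constant growing linearly with $n$. The
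optimal constant is unknown, and the natural candidate for the extremal
manifold is the unit round sphere $(S^n,g_0)$. F.~Wilhelm \cite{Wi}
showed that this sphere has the largest filling radius among manifolds
of sectional curvature at least $1$.

We show that the round sphere is locally optimal in Gromov's inequality,
in every dimension $n\ge3$. The only properties of the filling radius
that we need are due to M.~Katz \cite{Ka}. Throughout the paper we write
\[
\kappa=\frac1{n+1},\qquad L=\arccos(-\kappa),\qquad \sigma=\sin L .
\]
Thus $L$ is the spherical edge length of a regular simplex inscribed in
$S^n$.

\begin{theorem}[Katz]\label{katz}
One has $\FR(S^n,g_0)=L/2$. If a closed Riemannian manifold $M$ has a
subset $Y$ of diameter at most $D$, and every point of $M$ is within
distance $D$ of $Y$, then $\FR(M)\le D/2$.
\end{theorem}

\begin{theorem}\label{main}
Let $n\ge3$. Every smooth metric $g$ on $S^n$ which is sufficiently
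close to $g_0$ in the $C^{3n+14}$ topology satisfies
\[
\FR(S^n,g)\le\frac12\arccos\Bigl(-\frac1{n+1}\Bigr)
\Bigl(\frac{\vol(g)}{\vol(g_0)}\Bigr)^{1/n},
\]
with equality if and only if $g$ has constant curvature.
\end{theorem}

The theorem is local, and does not determine the optimal $c_n$. We have
not tried to reduce the number of derivatives.

The closest earlier results concern the length of the shortest closed
geodesic in place of the filling radius. They are due to
J.~C.~\'Alvarez Paiva and F.~Balacheff \cite{APB}, and to
A.~Abbondandolo and G.~Benedetti \cite{AB}, and rest on contact geometry.
In that problem the nearby Zoll metrics are extremal as well, whereas
Theorem~\ref{main} has no non-round case of equality.

Our method combines averaging over the orthogonal group, which goes back
to P.~Pu \cite{Pu}, with the use of interpolation to absorb a loss of
derivatives, as in the local rigidity theorems of \cite{CDS} and
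\cite{GL}. The difficulty is that the relevant integral transform has a
kernel, which has to be located and then treated at second order.

In Sections~\ref{two} and~\ref{three} we reduce Theorem~\ref{main} to
two propositions. The first is proved in Section~\ref{four}, and the
second in Sections~\ref{five} and~\ref{six}.

\section{Equilateral simplices and invisible modes}\label{two}

Let $N=n+2$, and fix unit vectors $u_1,\dots,u_N\in\R^{n+1}$ with
$u_i\cdot u_j=-\kappa$ for $i\ne j$. Then
\begin{equation}\label{frame}
\sum u_i=0,\qquad \sum u_i\otimes u_i=(1+\kappa)\,\mathrm{Id}.
\end{equation}
An \emph{edge} is a minimizing round arc $u_iu_j$. A bar denotes the
average over the edges or over the vertices, as appropriate.

Let $e_{ij}=e_{ji}$ be numbers attached to the edges, with $\ov e=0$.
Put $e_{ii}=0$ and
\begin{equation}\label{xi}
r_i=\sum_je_{ij},\qquad
\xi_i=\frac{\sigma}{2(1+\kappa)}\sum_j
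\Bigl(e_{ij}-\frac{r_i-r_j}N\Bigr)u_j .
\end{equation}
The coefficients in the last sum add up to zero. Hence
$\xi_i\cdot u_j=\frac\sigma2(e_{ij}-(r_i-r_j)/N)$. It follows that
$\xi_i$ is tangent to the sphere at $u_i$, and that moving the vertices
with velocities $\xi_i$ changes the length of $u_iu_j$ at the rate
$-e_{ij}$.

Consider a metric $g=g_0+h$ with $h$ small in $C^5$, and points $u,u'$ at
a round distance $\theta$ close to $L$. Let $\ell_g(u,u')$ be the length
of the $g$-geodesic joining them near the round arc $\gamma$. It is a
$C^3$ function of $(h,u,u')$, whose derivative in $h$ at $h=0$ is
\[
\delta(u,u')=\frac12\int_0^\theta h(\gamma',\gamma')\,ds .
\]
We write $\delta_{ij}=\delta(u_i,u_j)$. By the implicit function theorem,
there are unique $e$ near $0$, with $\ov e=0$, and $D(g)$ near $L$, such
that $\ell_g$ takes the value $D(g)$ on every pair of the points
$(u_i+\xi_i)/|u_i+\xi_i|$. To first order in $h$ we have
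$D(g)=L+\ov\delta$ and $e=\delta-\ov\delta$.

Every point of the round sphere is within $\pi/2<L$ of some $u_i$. So
Theorem~\ref{katz} applies to the displaced vertices, and gives
\begin{equation}\label{upper}
\FR(S^n,g)\le D(g)/2 .
\end{equation}
Define a linear form $T$ and a quadratic form $Q$, both continuous on
$C^5$, by the expansion
\begin{equation}\label{taylor}
F(h):=D(g)\Bigl(\frac{\vol(g_0)}{\vol(g)}\Bigr)^{1/n}
=L+T(h)+Q(h)+O(\|h\|_{C^5}^3).
\end{equation}
If $\int\tr h=0$, then $T(h)=\ov\delta$. We are looking for an element
$R\in O(n+1)$ with $F(R^*h)<L$.

We recall the decomposition of symmetric $2$-tensors on the sphere; see
\cite{Bo,RO}. The traceless divergence-free tensors split into
irreducible $O(n+1)$-modules $E_k$, $k\ge0$, with Young diagrams
$(k+2,2)$. For $k\ge3$, let $C_k$ consist of the tensors $\phi g_0$,
where $\phi$ is a spherical harmonic of degree $k$. Let $C_2$ consist of
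the tensors
\begin{equation}\label{ctwo}
h_x(v,v)=A(v,v)+A(x,x)|v|^2,
\end{equation}
where $A$ is a traceless symmetric form on $\R^{n+1}$. Such a tensor
differs from $2A(x,x)g_0$ by a Lie derivative of $g_0$.

We call the spaces $C_k$ and $E_k$ \emph{modes} of index $k$. They are
pairwise non-isomorphic, and have dimension $O(k^{n-1})$. The Casimir
operator, which is the Lichnerowicz Laplacian, acts on them by the scalars
\begin{equation}\label{casimir}
\lambda(C_k)=k(k+n-1),\qquad \lambda(E_k)=(k+2)(k+n+1)+2(n-1).
\end{equation}
Let $\Sl$ be the $L^2$-closed span of all the modes.

\begin{lemma}\label{slice}
If $g$ is sufficiently $C^{s+3}$-close to $g_0$, where $s\ge5$, then a
constant multiple of $g$ is isometric to $g_0+h$, where $h\in\Sl$ is
arbitrarily small in $C^s$.
\end{lemma}

\begin{proof}
This is the usual slice argument \cite{Eb}. By York's decomposition
\cite{Yo} and elliptic regularity, the space of $C^{s,1/2}$ symmetric
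tensors is the topological direct sum of the Lie derivatives of $g_0$,
the line $\R g_0$, and its intersection with $\Sl$. Let $Z$ range over
the $C^{s+1,1/2}$ vector fields orthogonal to the Killing fields. The map
$(Z,c,g)\mapsto e^c(\exp Z)^*g-g_0$ into $C^{s,1/2}$ is of class $C^1$.
Its projection to the first two summands has invertible derivative in
$(Z,c)$ at $(0,0,g_0)$. Now apply the implicit function theorem.
\end{proof}

\begin{definition}
A mode is \emph{invisible} if $T$ vanishes on it, and \emph{visible}
otherwise.
\end{definition}

\begin{proposition}\label{first}
Every mode other than $C_2$, $E_0$, $E_1$ and, when $n=3$, $E_3$, is
visible. On a visible mode of index $k$, the norm of $T$ with respect to
the $L^2$ metric is at least $c(k+1)^{-1/2}$, where $c=c(n)>0$.
\end{proposition}

\begin{proposition}\label{second}
If $h\ne0$ lies in an invisible mode, then the mean of $Q(R^*h)$ over
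$R\in O(n+1)$ is negative.
\end{proposition}

\begin{remark}
For $h\in\Sl$, the function $R\mapsto T(R^*h)$ has mean zero. So a
visible deformation shortens some simplex at first order, whereas an
invisible one shortens the average simplex at second order. The next
section shows that the two effects cannot cancel.
\end{remark}

\section{Filling radius of a nearly round metric}\label{three}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{slice}, we may assume that $g=g_0+h$, where $h\in\Sl$ is
small in $C^{3n+11}$. Write $h=h_0+h_1$, where $h_0$ is the component in
the finite-dimensional sum of the invisible modes. Denote by $|h_0|$ its
$L^2$ norm, and set $\varphi(R)=T(R^*h)=T(R^*h_1)$. The constants below
depend only on $n$.

Let $E$ be a visible mode of index $k$, let $T_E$ be the restriction of
$T$ to $E$, and let $h_E$ be the component of $h$ in $E$. Schur
orthogonality gives
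\[
\frac{\|T_E\|^2\|h_E\|_{L^2}^2}{\dim E}
=\int\varphi(R)\,T(R^*h_E)\,dR
\le\|\varphi\|_{L^1}\|T_E\|\,\|h_E\|_{L^2}.
\]
By Proposition~\ref{first}, we have
$\|h_E\|_{L^2}\le C(k+1)^{n-1/2}\|\varphi\|_{L^1}$. In view of
\eqref{casimir}, summing over the modes yields
\begin{equation}\label{weak}
\|h_1\|_{H^{-n-1}}\le C\|\varphi\|_{L^1}.
\end{equation}
By the Sobolev embedding and interpolation,
\begin{equation}\label{interp}
\|h_1\|_{C^5}^2\le C\|h_1\|_{H^{n+5}}^2
\le C\|h\|_{H^{3n+11}}\|\varphi\|_{L^1}.
\end{equation}

Let $F_*=\min_RF(R^*h)$. By \eqref{taylor}, uniformly in $R$,
\[
F(R^*h)-L\le\varphi(R)+Q(R^*h_0)+\mathcal E,
\]
where
$\mathcal E=C(|h_0|\,\|h_1\|_{C^5}+\|h_1\|_{C^5}^2+|h_0|^3)$. The mean
of $Q(R^*h_0)$ is an invariant quadratic form in $h_0$, so it has no
cross terms between distinct modes. Averaging over $R$ and using
Proposition~\ref{second}, we obtain
\[
F_*-L\le-c|h_0|^2+\mathcal E .
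\]
Since $\varphi$ has mean zero, $\min\varphi\le-\frac12\|\varphi\|_{L^1}$.
Evaluating at a minimum point of $\varphi$, we also obtain
\[
F_*-L\le-\tfrac12\|\varphi\|_{L^1}+C|h_0|^2+\mathcal E .
\]
A convex combination, with a small weight on the second inequality, gives
\[
F_*-L\le-c'\bigl(|h_0|^2+\|\varphi\|_{L^1}\bigr)+\mathcal E,\qquad c'>0 .
\]
By Young's inequality and \eqref{interp}, we have
$\mathcal E\le\frac{c'}2(|h_0|^2+\|\varphi\|_{L^1})$ once $h$ is small
enough. Together with \eqref{weak}, this shows that $F_*<L$ unless $h=0$.
The metrics $R^*g$ are all isometric to $g$, so the theorem follows from
\eqref{upper} and Theorem~\ref{katz}.
\end{proof}

\section{Visible modes}\label{four}

In this section we prove Proposition~\ref{first}. A tensor $h$ is
determined by the function $H(x,v)=h_x(v,v)$ on orthonormal pairs. Let
$a,b\in\C^{n+1}$ satisfy $a\cdot a=a\cdot b=b\cdot b=0$, and consider
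\begin{equation}\label{test}
H(x,v)=(a\cdot x)^k
\bigl((a\cdot x)(b\cdot v)-(a\cdot v)(b\cdot x)\bigr)^p .
\end{equation}
These are the highest weight vectors. They span the complexification of
$C_k$ when $p=0$ and $k\ge3$, and that of $E_k$ when $p=2$.

\begin{lemma}
For all large $k$, the norm of $T$ on $C_k$ and on $E_k$ is at least
$ck^{-1/2}$.
\end{lemma}

\begin{proof}
Choose an interior point $x$ of the edge $u_1u_2$ other than its
midpoint, and let $t$ be the unit tangent there. Since $n\ge3$, the point
$-x$ lies on no edge. The hyperplane $t^\perp$ contains no vertex, so it
meets the edges in finitely many points. Hence there is a unit vector
$w\perp x,t$ such that the great circle through $x$ and $w$ meets the
edges only at $x$. Choose a unit vector $t'\perp x,t,w$, and put
$a=x+iw$, $b=t+it'$.

The functions \eqref{test} are then bounded uniformly in $k$. On $u_1u_2$
we have $H=\cos^ks$, where $s$ is the distance from $x$. On the other
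edges $H$ is exponentially small in $k$. The lemma follows.
\end{proof}

It remains to prove visibility for $p=0$, $k\ge3$ and for $p=2$, $k\ge2$,
with the one stated exception. We use the coordinates $a_i=a\cdot u_i$
and $b_i=b\cdot u_i$. By \eqref{frame}, they are subject only to
\begin{equation}\label{null}
\sum a_i=\sum b_i=\sum a_i^2=\sum a_ib_i=\sum b_i^2=0 .
\end{equation}
Parametrize an edge as $\alpha u_i+\beta u_l$, where
$\alpha=\sin(L-s)/\sigma$ and $\beta=\sin s/\sigma$. Up to a positive
factor, the value of $T$ on \eqref{test} is
\begin{equation}\label{psi}
\Psi=\sum_{i<l}(a_ib_l-a_lb_i)^p\int_0^L(\alpha a_i+\beta a_l)^k\,ds .
\end{equation}
We must show that $\Psi$ does not vanish identically on \eqref{null}.
For $0\le j\le k$, put $I_j=\int_0^L\alpha^{k-j}\beta^j\,ds=I_{k-j}$.

\begin{lemma}\label{moments}
We have $I_j>I_{j+1}$ when $2j+1<k$, and
\begin{equation}\label{rec}
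(k-j)I_{j+1}-jI_{j-1}=\kappa(k-2j)I_j\qquad(0<j<k).
\end{equation}
If $k=2m\ge4$, then $I_{m-1}\le\frac4\pi I_m$.
\end{lemma}

\begin{proof}
The first claim holds because the sequence $I_j$ is symmetric and
strictly log-convex. For \eqref{rec}, integrate the derivative of
$\alpha^{k-j}\beta^j$, using $\sigma\alpha'=\kappa\alpha-\beta$ and
$\sigma\beta'=\alpha-\kappa\beta$.

For the last claim, substitute $t=\beta/\alpha$ and put $w=t+1/t$. Then
$I_{m-1}/I_m$ is the mean of $w/2$ for the measure
$(w-2\kappa)^{-m-1}dt/t$ on $(0,\infty)$. The density of this measure
with respect to $w^{-3}dt/t$ is a decreasing function of $w$. Hence the
mean is at most the mean for $w^{-3}dt/t$, which is $4/\pi$.
\end{proof}

Let $\omega=e^{2\pi i/3}$ and $\pi_j=\sum a_i^j$. For $p=0$, the
relations $\pi_1=\pi_2=0$ give
\begin{equation}\label{power}
\Psi=\Bigl((n+1)I_0-\frac12\sum_{j=1}^{k-1}\binom kjI_j\Bigr)\pi_k
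+\frac12\sum_{j=3}^{k-3}\binom kjI_j\pi_j\pi_{k-j}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{first} for $n\ge4$]
Put $d=k+2p$, and assume first that $d\ge6$. We use six coordinates, set
the others equal to zero, and take $a=a^0+yb$ with $y$ a variable.

The first choice is
\[
a^0=(t_0,t_1,t_2,-\eps,-\eps,-\eps),\qquad b=(0,0,0,1,\omega,\omega^2),
\]
where $t_i=\omega^i+\eps-\eps^2\omega^{-i}$. It satisfies \eqref{null}.
Modulo $\eps^3$, the quantity $\rho_q=\frac13\sum t_i^q$ equals $1$,
$q\eps$ or $\frac12q(q-3)\eps^2$, according as $q\equiv0,1$ or $2\pmod3$.

Let $j=3-p$. The edges joining the two triples contribute to the
coefficient of $y^j$ in $\Psi$ the amount
\[
9\binom kj\Bigl(\rho_{d-3}I_j-(k-j)\eps\rho_{d-4}I_{j+1}
+\binom{k-j}2\eps^2\rho_{d-5}I_{j+2}\Bigr)+O(\eps^3).
\]
The term of any other edge is either independent of $y$ or homogeneous of
degree $k+p$ in $(\eps,y)$, so it contributes $O(\eps^{d-3})$. Modulo
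$\eps^3$, the expression in parentheses is as follows.
\begin{itemize}
\item If $d\equiv0\pmod3$, it is $I_j\ne0$.
\item If $d\equiv1\pmod3$, it is $\eps((k-j+p)I_j-(k-j)I_{j+1})$. By
Lemma~\ref{moments}, this is nonzero unless $p=0$ and $k=7$.
\item If $d=8$, it is $5\eps^2(3I_3-4I_4)$ for $p=0$, and
$4\eps^2(2I_1-3I_2)$ for $p=2$. Both are nonzero by Lemma~\ref{moments},
since $4/\pi<4/3$.
\end{itemize}

For $d\equiv2\pmod3$ and $d>8$, choose instead
\[
a^0=(1,\omega,\omega^2,\eps,\eps\omega^2,\eps\omega),\qquad
b=(-\eps,-\eps\omega^2,-\eps\omega,1,\omega,\omega^2),
\]
and let $j=4-p$. Only the edges joining the two triples contribute to the
coefficient of $\eps y^j$. By \eqref{rec}, this coefficient is
\[
9\binom kj\bigl((k-j)I_{j+1}-jI_{j-1}\bigr)
=9\binom kj\kappa(d-8)I_j\ne0 .
\]

There remain the cases $p=0$, $k=3,4,5,7$, for which we use
\eqref{power}. The sums $\pi_3,\dots,\pi_N$ can be prescribed freely.
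By \eqref{rec}, the coefficient of $\pi_k$ for $k=3,4,5$ equals,
respectively,
\[
(n+1)I_0-3I_1,\qquad nI_0-(4+2\kappa)I_1,\qquad (4n-18+4\kappa)I_2 .
\]
The first and the third are clearly nonzero. The second is positive,
because $I_0=3I_2-2\kappa I_1>1.8\,I_1$ when $k=4$. For $k=7$ and
$n\ge5$, the term $\pi_3\pi_4$ shows that $\Psi\not\equiv0$. Finally, let
$k=7$ and $n=4$. Then $\pi_7=\frac7{12}\pi_3\pi_4$, and \eqref{rec} gives
$(I_0,I_1,I_2)=(\frac{137}{25},\frac{53}{25},\frac{19}{15})I_3$. Hence
$\Psi=\frac{274}{25}I_3\pi_7\not\equiv0$.
\end{proof}

In dimension three there is no room for two triples, and we argue
arithmetically.

\begin{proof}[Proof of Proposition~\ref{first} for $n=3$]
Here $\kappa=1/4$. Let $z$ be a root of $z^2+3z+6=0$. For $q=1,2,3,4$, the
numbers $z^q+\bar z^q$ are $-3,-3,27,-63$. So \eqref{null} holds for
\begin{equation}\label{line}
a=a^0+yb,\qquad a^0=(1,\omega,\omega^2,0,0),\qquad b=(1,1,1,z,\bar z).
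\end{equation}

\emph{Even $k=2m$.} The number $e^{iL}$ is algebraic, so $L$ is
transcendental by the Hermite--Lindemann theorem. For rational $y$, expand
the integrands of \eqref{psi} in exponentials. This expresses $\Psi$ as an
algebraic number plus a nonzero rational multiple of $L\Lambda(y)$, where
\[
\Lambda(y)=\sum_{i<l}(a_ib_l-a_lb_i)^p(2a_i^2+a_ia_l+2a_l^2)^m .
\]
It therefore suffices to show that the polynomial $\Lambda$ is nonzero.
Let $j\in\{0,1,2\}$ be congruent to $k+p$ modulo $3$. The coefficient of
$y^j$ in $\Lambda/3$ is the same as in
\[
2\re\Bigl(z^p\bigl(2+(4+z)y-5(2+z)y^2\bigr)^m\Bigr)
+(-3)^{p/2}(-1-5y+5y^2)^m .
\]
With $\iota=(-1)^m$, it is given by the following table.
\[
\begin{array}{c|c|c}
j&p=0&p=2\\ \hline
0&2^{m+1}+\iota&-3(2^m+\iota)\\
1&5m(2^{m-1}+\iota)&15m(2^{m-1}-\iota)\\
2&\frac{5m}2\bigl(2^{m-2}(m-5)+\iota(5m-7)\bigr)
&\frac{15m}2\bigl(7\cdot2^{m-2}(m-5)-\iota(5m-7)\bigr)
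\end{array}
\]
For $p=0$ we have $m\ge2$. In the last row, $m=4,7,10,\dots$ for $p=0$,
and $m=3,6,9,\dots$ for $p=2$. None of these entries vanishes.

\emph{Odd $k$.} Divide all the $I_j$ by $I_{(k-1)/2}$. By \eqref{rec},
they become rational. Let $v_2$ be the $2$-adic valuation. Since $k-2j$ is
odd, downward induction in \eqref{rec} gives
\[
v_2(I_{j-1})=v_2(I_j)-2-v_2(j)\qquad(1\le j<k/2).
\]
Hence the numbers $\gamma_j=\binom kjI_j$ satisfy
\begin{equation}\label{adic}
v_2(\gamma_j/\gamma_1)\ge v_2(k-1)+2\qquad(2\le j<k/2).
\end{equation}
We have $\Psi=\sum_{j<k/2}\gamma_jB_j$, where
$B_j=\sum_{i\ne l}(a_ib_l-a_lb_i)^pa_i^ja_l^{k-j}$.

If $p=0$, the $B_j$ are integer polynomials in the elementary symmetric
functions $e_3,e_4,e_5$ of the $a_i$, which are free. By \eqref{rec},
\[
\gamma_0B_0+\gamma_1B_1=(4I_0-kI_1)\pi_k=2(k-1)(2I_2-I_1)\pi_k .
\]
The numerical factor has valuation $v_2(\gamma_1)+v_2(k-1)+1$. By Waring's
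formula, $\pi_k$ has an odd coefficient: it is $\pm3$ at a power of $e_3$,
or $\pm k$ at a monomial $e_3^qe_4$ or $e_3^qe_5$. So $\Psi\not\equiv0$ by
\eqref{adic}.

If $p=2$ and $k\ge5$, we use \eqref{line}. Then $B_j\in\mathbb Z[y]$,
$B_0=0$, and
\[
B_1=3\sum_l\bigl(b_l^2+10y(a_l^0)^2\bigr)a_l^{k-1}.
\]
For $j<k-1$ with $j\equiv k-1\pmod3$, the coefficient of $y^j$ in $B_1/9$
is $\binom{k-1}j+10\binom{k-1}{j-1}$. For $j=0,1,2$ it equals
\[
1,\qquad k+9,\qquad\tfrac12(k-1)(k+18).
\]
Its valuation is less than $v_2(k-1)+2$, except when $j=1$ and
$k\equiv7\pmod8$. In that case the coefficient for $j=4$ is odd. Again
$\Psi\not\equiv0$ by \eqref{adic}.
\end{proof}

\section{The averaged second variation}\label{five}

Fix $h\ne0$ in an invisible mode, with Casimir eigenvalue $\lambda$. Angle
brackets denote the mean over $R\in O(n+1)$ of a quantity computed for
$R^*h$. For a quantity attached to one edge, this is its mean over the
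manifold of orthonormal pairs $(x,v)$. Let $\|\cdot\|$ and
$(\cdot,\cdot)$ be the norm and the product of $L^2$ for the invariant
probability measure on that manifold. Put $\mu=\|H\|^2$, so that
\begin{equation}\label{mu}
n(n+2)\mu=\langle2|h|^2+(\tr h)^2\rangle .
\end{equation}

Let $X$ generate the round geodesic flow. Let $\nabla_x$ and $\nabla_v$ be
the gradients in $x$ and in $v$ along the directions orthogonal to both
$x$ and $v$. Write $H=\sum H_m$, where $XH_m=imH_m$; we call $m$ the
\emph{frequency}. The operator $D_\pm=\nabla_x\pm i\nabla_v$ changes the
frequency by $\mp1$, and
\begin{equation}\label{ladder}
\|D_\pm H_m\|^2=\bigl(\lambda-m^2\pm(n-1)m\bigr)\|H_m\|^2 .
\end{equation}
Indeed, lift the functions to $O(n+1)$. The Casimir identity reads
\[
\|XH_m\|^2+\|\nabla_xH_m\|^2+\|\nabla_vH_m\|^2=\lambda\|H_m\|^2 .
\]
The cross term in \eqref{ladder} follows by integration by parts, since
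each of the $n-1$ components of $\nabla_x$ has commutator $X$, up to a
common sign, with the corresponding component of $\nabla_v$. The sign can
be read off from linear functions of $x-iv$, which have frequency $1$ and
are killed by $D_-$.

Define the normal field
\begin{equation}\label{force}
f=\tfrac12(\nabla_xH-X\nabla_vH)
=\tfrac14\sum_m\bigl((2-m)D_+H_m+(2+m)D_-H_m\bigr).
\end{equation}
For $m\ge0$, let $\nu_m$ be the squared norm of the part of $f$ with
frequencies $\pm m$. Put
\[
G_m=\frac L{m^2-1}+\frac{2(\cos mL+\kappa)}{\sigma(m^2-1)^2}\quad(m\ne1),
\qquad G_1=\frac L4\Bigl(1+\frac{\kappa L}\sigma\Bigr).
\]
Let $r_i$ and $\xi_i$ be given by \eqref{xi} with $e=\delta$. A dot denotes
the derivative as the vertices move with velocities $\xi_i$.

\begin{lemma}\label{formula}
We have $\langle Q\rangle=U+V$, where
\begin{align*}
U&=L\Bigl(\frac{(n+1)\mu}8-\frac{\langle(\tr h)^2\rangle}{4n}\Bigr)
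-\frac12\sum_{m\ge0}G_m\nu_m,\\
V&=\Bigl\langle\ov{\dot\delta}+\frac\kappa{2\sigma}\ov{\delta^2}
-\frac{\sigma\kappa}{1+\kappa}\ov{r^2}\Bigr\rangle .
\end{align*}
\end{lemma}

\begin{proof}
Write $\ell_{g_0+th}=\theta+t\delta+t^2\delta^{(2)}+O(t^3)$. Since
$\ov\delta=0$, the displaced vertices have round distances
$L-t\delta_{ij}+t^2\eps_{ij}+O(t^3)$, for some numbers $\eps_{ij}$. The
coefficient of $t^2$ in $D(g_0+th)$ is
$\ov\eps+\ov{\dot\delta}+\ov{\delta^{(2)}}$.

The Gram matrix of the $n+2$ vertices is singular for all $t$. At $t=0$ its
kernel is spanned by $(1,\dots,1)$, and its other eigenvalues equal
$1+\kappa$. Its off-diagonal entries change by
\[
t\sigma\delta_{ij}+t^2\bigl(\tfrac\kappa2\delta_{ij}^2-\sigma\eps_{ij}\bigr)
+O(t^3).
\]
The vanishing of the Schur complement at order $t^2$ says that
\[
\sum_{i\ne j}\bigl(\tfrac\kappa2\delta_{ij}^2-\sigma\eps_{ij}\bigr)
=\frac{\sigma^2}{1+\kappa}\sum_ir_i^2 .
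\]
Hence $\langle\ov\eps+\ov{\dot\delta}\rangle=V$.

Now displace an edge by $t$ times a normal field $Y$ vanishing at its
ends. The coefficient of $t^2$ in its length for $g_0+th$ is
\[
\int_0^L\bigl(-\tfrac18H^2+f\cdot Y+\tfrac12|Y'|^2-\tfrac12|Y|^2\bigr)ds .
\]
Minimizing over $Y$, we get
$\delta^{(2)}=-\frac18\int H^2-\frac12\int f\cdot Gf$, where $G$ is the
inverse of $-d^2/ds^2-1$ with Dirichlet conditions on $[0,L]$. Direct
integration gives $\int_0^Le^{-ims}G(e^{ims})\,ds=G_m$. Distinct
frequencies are orthogonal, so
$\langle\delta^{(2)}\rangle=-L\mu/8-\frac12\sum G_m\nu_m$.

Finally, the volume factor in \eqref{taylor} contributes
$\frac Ln\langle\frac14|h|^2-\frac18(\tr h)^2\rangle$. By \eqref{mu}, the
last two quantities add up to $U$.
\end{proof}

By \eqref{test}, the frequencies of $H$ are $\pm1$ for the mode $E_1$, and
$\pm1,\pm3$ for $E_3$. For these two modes, put $w_m=2\|H_m\|^2$ and
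\[
c_0=2\re(D_+H_1,D_-H_{-1}),\qquad c_2=2\re(D_+H_3,D_-H_1).
\]
Then $\mu=w_1+w_3$, and \eqref{ladder} and \eqref{force} give
\begin{equation}\label{nu}
\begin{aligned}
16\nu_0&=(\lambda+n-2)w_1+c_0,\\
16\nu_2&=9(\lambda-n)w_1+(\lambda+3n-12)w_3-6c_2,\\
16\nu_4&=25(\lambda-3n-6)w_3 .
\end{aligned}
\end{equation}
Similarly, let $K=\sum s_mH_m$, where the real sequence $s_m$ is even or
odd in $m$. Then $4\|\nabla_xK\|^2$ and $4\|\nabla_vK\|^2$ equal,
respectively,
\begin{equation}\label{grad}
2(\lambda-1)s_1^2w_1+2(\lambda-9)s_3^2w_3
\pm(2s_1s_3c_2+s_1s_{-1}c_0).
\end{equation}
Since $h$ is traceless, $H$ is a spherical harmonic of degree two on each
unit tangent sphere. Thus $(\nabla_vH,\nabla_vK)=2n(H,K)$. Polarizing
\eqref{grad}, we find
\begin{equation}\label{cc}
c_2=(2\lambda-18-8n)w_3,\qquad c_0+c_2=(2\lambda-2-8n)w_1 .
\end{equation}

\section{Negativity along invisible modes}\label{six}

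We prove Proposition~\ref{second} by examining the four modes left by
Proposition~\ref{first}. Put $S=\sum u_i\otimes u_i$. By \eqref{xi},
\begin{equation}\label{sdot}
\dot S=\frac\sigma{1+\kappa}\sum_{i\ne j}\delta_{ij}\,u_i\otimes u_j .
\end{equation}
In the first three cases we will write $\delta=\chi(\theta)P(u,u')$ with
$P$ a polynomial. Since $\dot\theta=-\delta$, Lemma~\ref{formula} then
gives
\begin{equation}\label{vbound}
V\le\chi(L)\bigl\langle\ov{\dot P}\bigr\rangle
-\Bigl(\frac{\chi'(L)}{\chi(L)}-\frac\kappa{2\sigma}\Bigr)\|\delta\|^2 .
\end{equation}

\begin{lemma}
For the mode $C_2$, we have $U+V<0$.
\end{lemma}

\begin{proof}
Let $h$ be given by \eqref{ctwo}, and put $\Phi=\|A(x,x)\|^2$. The function
$H$ is the trace of $A$ on the plane of $x$ and $v$, so it has frequency
$0$. By \eqref{ladder} and \eqref{force}, we have
$\nu_1=\lambda\mu/2=(n+1)\mu$. Also $\tr h=(n-1)A(x,x)$ and
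$\mu=2(1-1/n)\Phi$. Since $G_1>L/4$,
\[
U=\tfrac14L\mu-\tfrac12(n+1)G_1\mu<0 .
\]

Take $\chi=\theta/(2\sin^2\theta)$ and
$P=A(u,u)+A(u',u')-2(u\cdot u')A(u,u')$. Then
$\chi'(L)/\chi(L)=1/L+2\kappa/\sigma$. For any $N$ unit vectors, the sum
of $P$ over all pairs is $N\tr(AS)-\tr(AS^2)$. Its derivative is
$(N-2-2\kappa)\tr(A\dot S)$. By \eqref{sdot},
$\langle\ov{\dot P}\rangle$ is therefore a positive multiple of
\[
\langle P(u_1,u_2)A(u_1,u_2)\rangle
=2\kappa\bigl(\langle A(u_1,u_2)^2\rangle-\Phi\bigr).
\]
Now $\langle A(u_1,u_2)^2\rangle=\kappa^2\Phi+\sigma^2\|A(x,v)\|^2$, and
$\|A(x,v)\|^2=\frac{n+1}{2n}\Phi\le\Phi$. So $V\le0$ by \eqref{vbound}.
\end{proof}

\begin{lemma}
For the modes $E_0$ and $E_1$, we have $U+V<0$.
\end{lemma}

\begin{proof}
Regard $h_x$ as a symmetric form on $\R^{n+1}$ with $x$ in its kernel. It
is traceless, and by \eqref{test} its entries are spherical harmonics of
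degree $k+2$. We can take $P=h_u(u',u')+h_{u'}(u,u)$, with
\[
\chi=\frac\theta{4\sin^2\theta}\ \text{ for }E_0,\qquad
\chi=\frac{\tan(\theta/2)}{2\sin^2\theta}\ \text{ for }E_1 .
\]
The sum of $P$ over all pairs is $\tr(MS)$, where $M=\sum h_{u_i}$. Since
$\dot M$ is traceless and $S$ is scalar, the derivative of this sum is
$\tr(M\dot S)$. Thus
\begin{equation}\label{pdot}
\ov{\dot P}=\frac{2\sigma}{1+\kappa}\,\ov{\delta_{ij}M(u_i,u_j)} .
\end{equation}

For $E_0$, we have $M=0$ by \eqref{frame}, so $V\le0$ by \eqref{vbound}.
The function $H$ has frequency $0$ and $\lambda=4n$. Hence $\nu_1=2n\mu$,
and $U=\frac18(n+1)L\mu-nG_1\mu<0$.

For $E_1$, we have $\lambda=5n+4$ and $w_3=0$. Equations \eqref{cc} and
\eqref{nu} give $\nu_0=\frac12(n+1)\mu$ and $\nu_2=\frac94(n+1)\mu$. Also
$\|\delta\|^2=\mu\sin^2(L/2)=\frac12(1+\kappa)\mu$. The terms of $U$
proportional to $L$ cancel, and we are left with
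\[
U=-\frac{n+3}{2\sigma}\|\delta\|^2 .
\]
The normalized zonal harmonic of degree three is $((n+3)t^3-3t)/n$.
Evaluating it at $t=1$ and $t=-\kappa$, and using \eqref{mu}, we get
\[
\langle|M|^2\rangle=\frac{N(n+3)\sigma^2}n\langle|h|^2\rangle
=\tfrac12N(n+2)(n+3)\sigma^2\mu .
\]
By \eqref{frame}, $\sum_{i,j}M(u_i,u_j)^2=(1+\kappa)^2|M|^2$. We have
$\chi(L)=(1+\kappa)/(2\sigma^3)$, so the Cauchy--Schwarz inequality in
\eqref{pdot} yields
\[
\chi(L)\bigl\langle\ov{\dot P}\bigr\rangle
\le\sqrt{\frac{(n+2)(n+3)}n}\;\|\delta\|^2 .
\]
Finally, $\chi'(L)/\chi(L)=(1+2\kappa)/\sigma$ and $\sigma<1$. Therefore
\[
U+V\le\Bigl(-\frac{n+5}2+\sqrt{n+5+\frac6n}\,\Bigr)\|\delta\|^2<0 .
\qedhere
\]
\end{proof}

\begin{lemma}
Let $n=3$, and suppose that $E_3$ is invisible. Then $U+V<0$ for this mode.
\end{lemma}

\begin{proof}
Here $\lambda=39$ and $\sigma=\sqrt{15}/4$. By \eqref{cc}, we have
$c_2=36w_3$ and $c_0=52w_1-36w_3$. Since $h$ is traceless and
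divergence-free, $XH$ is a spherical harmonic of degree three on each unit
tangent sphere. So $\|\nabla_vXH\|^2=12\|XH\|^2$. By \eqref{grad} with
$s_m=m$, this says that $5w_1=9w_3$. We scale $h$ so that
\[
w_1=9,\qquad w_3=5,\qquad c_0=288,\qquad c_2=180 .
\]
Then \eqref{nu} gives
$(\nu_0,\nu_2,\nu_4)=(\frac{81}2,126,\frac{375}2)$. The terms of $U$
proportional to $L$ cancel again, and
\[
U=-\frac1\sigma\Bigl(\frac{405}8-\frac{35}4+\frac{125}{192}\Bigr)<-43.9 .
\]

Describe an edge by its length $\theta$, its midpoint $x$, and its unit
tangent $v$ at $x$. Then $\delta=\sum s_mH_m$ with $s_m=\sin(m\theta/2)/m$.
At $\theta=L$ we have $s_1^2=5/8$ and $s_3=s_1/6$. Using \eqref{grad}, we
find
\begin{equation}\label{numbers}
\begin{gathered}
\|\delta\|^2<5.72,\qquad\|X\delta\|^2<6.5,\qquad
(\delta,\partial_\theta\delta)=\tfrac{31}{16}\sigma>1.87,\\
\|\nabla_x\delta\|^2<163,\qquad\|\nabla_v\delta\|^2<54 .
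\end{gathered}
\end{equation}
As the vertices move, $\dot x=\tau v+\eta$ and $\dot v=-\tau x+\zeta$, where
\[
\eta=\frac{\xi_i^\perp+\xi_j^\perp}{2\cos(L/2)},\qquad
\zeta=\frac{\xi_j^\perp-\xi_i^\perp}{2\sin(L/2)},
\]
and $\perp$ denotes the component orthogonal to $u_i$ and $u_j$. Therefore
\begin{equation}\label{young}
\begin{aligned}
\dot\delta&=\nabla_x\delta\cdot\eta+\nabla_v\delta\cdot\zeta
+\tau X\delta-\delta\,\partial_\theta\delta\\
&\le\tfrac18|\nabla_x\delta|^2+\tfrac1{18}|\nabla_v\delta|^2
+\tfrac16(X\delta)^2-\delta\,\partial_\theta\delta
+2|\eta|^2+\tfrac92|\zeta|^2+\tfrac32\tau^2 .
\end{aligned}
\end{equation}

We claim that every edge function $\delta_{ij}$ with $\ov\delta=0$ satisfies
\begin{equation}\label{claim}
2\ov{|\eta|^2}+\tfrac92\ov{|\zeta|^2}+\tfrac32\ov{\tau^2}
+\frac1{8\sigma}\ov{\delta^2}-\frac\sigma5\ov{r^2}
\le\frac72\,\ov{\delta^2}.
\end{equation}
Both sides are quadratic forms invariant under permutations of the five
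vertices. The space of such edge functions is the sum of two irreducible
representations, of dimensions five and four. So it suffices to check
\eqref{claim} on each of them, with $\ov{\delta^2}=1$.

The first is defined by $r_i=0$ for all $i$. On it, \eqref{xi} gives
$\sum\xi_i=0$ and $\ov{|\xi|^2}=3/4$, and the component of $\xi_i$ in the
direction of the edge $u_iu_j$ is $\delta_{ij}/2$. Hence
$\ov{|\xi_i^\perp|^2}=1/2$ and $\ov{\xi_i^\perp\cdot\xi_j^\perp}=-1/4$, so
that
\[
\ov{|\eta|^2}=\tfrac13,\qquad\ov{|\zeta|^2}=\tfrac35,\qquad\tau=0 .
\]
The left side of \eqref{claim} is less than $3.496$.

The second consists of the functions
$\delta_{ij}=\tan(L/2)\,q\cdot(u_i+u_j)$ with $q\in\R^4$, and the
normalization means that $|q|^2=8/5$. Here $\xi_i=q-(q\cdot u_i)u_i$. Thus
$\eta=q^\perp/\cos(L/2)$, $\zeta=0$ and $\tau=\cos(L/2)\,q\cdot v$, so that
\[
\ov{|\eta|^2}=\tfrac{32}{15},\qquad\ov{\tau^2}=\tfrac3{20},\qquad
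\ov{r^2}=6 .
\]
The left side of \eqref{claim} is less than $3.46$. This proves the claim.

Combining \eqref{numbers}, \eqref{young} and \eqref{claim}, we obtain
\[
V\le\frac{163}8+\frac{54}{18}+\frac{6.5}6-1.87+\frac72\cdot5.72<42.7 .
\]
Hence $U+V<0$.
\end{proof}

This completes the proof of Proposition~\ref{second}, and with it the proof
of Theorem~\ref{main}.

\begin{thebibliography}{LLNR}

\bibitem[AB]{AB} A.~Abbondandolo and G.~Benedetti, \emph{On the local
systolic optimality of Zoll contact forms}, Geom. Funct. Anal. \textbf{33}
(2023), 299--363.

\bibitem[APB]{APB} J.~C.~\'Alvarez Paiva and F.~Balacheff, \emph{Contact
geometry and isosystolic inequalities}, Geom. Funct. Anal. \textbf{24}
(2014), 648--669.

\bibitem[Bo]{Bo} M.~Boucetta, \emph{Spectre des Laplaciens de Lichnerowicz
sur les sph\`eres et les projectifs r\'eels}, Publ. Mat. \textbf{43} (1999),
451--483.

\bibitem[CDS]{CDS} C.~Croke, N.~Dairbekov and V.~Sharafutdinov, \emph{Local
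boundary rigidity of a compact Riemannian manifold with curvature bounded
above}, Trans. Amer. Math. Soc. \textbf{352} (2000), 3937--3956.

\bibitem[Eb]{Eb} D.~Ebin, \emph{The manifold of Riemannian metrics}, Proc.
Sympos. Pure Math. \textbf{15} (1970), 11--40.

\bibitem[Gr]{Gr} M.~Gromov, \emph{Filling Riemannian manifolds},
J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem[GL]{GL} C.~Guillarmou and T.~Lefeuvre, \emph{The marked length
spectrum of Anosov manifolds}, Ann. of Math. \textbf{190} (2019), 321--344.

\bibitem[Ka]{Ka} M.~Katz, \emph{The filling radius of two-point homogeneous
spaces}, J. Differential Geom. \textbf{18} (1983), 505--511.

\bibitem[LLNR]{LLNR} Y.~Liokumovich, B.~Lishak, A.~Nabutovsky and R.~Rotman,
\emph{Filling metric spaces}, Duke Math. J. \textbf{171} (2022), 595--620.

\bibitem[Na]{Na} A.~Nabutovsky, \emph{Linear bounds for constants in Gromov's
systolic inequality and related results}, Geom. Topol. \textbf{26} (2022),
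3123--3142.

\bibitem[Pa]{Pa} P.~Papasoglu, \emph{Uryson width and volume}, Geom. Funct.
Anal. \textbf{30} (2020), 574--587.

\bibitem[Pu]{Pu} P.~M.~Pu, \emph{Some inequalities in certain nonorientable
Riemannian manifolds}, Pacific J. Math. \textbf{2} (1952), 55--71.

\bibitem[RO]{RO} M.~Rubin and C.~Ord\'o\~nez, \emph{Eigenvalues and
degeneracies for $n$-dimensional tensor spherical harmonics}, J. Math. Phys.
\textbf{25} (1984), 2888--2894.

\bibitem[We]{We} S.~Wenger, \emph{A short proof of Gromov's filling
inequality}, Proc. Amer. Math. Soc. \textbf{136} (2008), 2937--2941.

\bibitem[Wi]{Wi} F.~Wilhelm, \emph{On the filling radius of positively curved
manifolds}, Invent. Math. \textbf{107} (1992), 653--668.

\bibitem[Yo]{Yo} J.~W.~York, \emph{Conformally invariant orthogonal
decomposition of symmetric tensors on Riemannian manifolds and the
initial-value problem of general relativity}, J. Math. Phys. \textbf{14}
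(1973), 456--464.

\end{thebibliography}

\end{document}
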